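\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Mi}{\mathbb R^{n+1}_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bn}{\bar\nabla}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\subjclass[2020]{53E10, 53C42, 53C50}

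\begin{document}

\title[Entire space-like self-shrinking hypersurfaces]
{The classification of entire space-like self-shrinking hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire space-like self-shrinkers of the mean curvature flow in Minkowski space $\mathbb R^{n+1}_1$, with no assumption on completeness, growth, convexity or symmetry. Up to time reversal, a non-flat one is convex and its domain of dependence is a regular domain containing the origin. For every such domain $\mathcal D$ there is a number $s_*>0$ such that $s\mathcal D$ is the domain of dependence of exactly zero, one or two self-shrinkers, according as $s<s_*$, $s=s_*$ or $s>s_*$.
\end{abstract}
\maketitle

\section{Introduction}

Minkowski space $\Mi$, $n\ge1$, is $\R^n\times\R$ with the quadratic form
$$Q(X)=\ip XX=|x|^2-t^2,\qquad X=(x,t).$$
An \emph{entire space-like hypersurface} $M$ is the graph of a smooth function $u:\R^n\to\R$ with $|Du|<1$. These are exactly the connected, properly immersed space-like hypersurfaces (see \cite[\S1]{BSS}). Let $F=(x,u(x))$ be the position vector and put $w=(1-|Du|^2)^{-1/2}$. The future unit normal, the induced metric, the second fundamental form and the mean curvature are
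$$\nu=w(Du,1),\qquad g_{ij}=\de_{ij}-u_iu_j,\qquad A_{ij}=wu_{ij},\qquad H=g^{ij}A_{ij}.$$

The mean curvature flow moves $M$ with velocity $H\nu$; see \cite{LL} for its theory and history. We call $M$ a \emph{self-shrinker} if $H\nu=-\frac12F^N$, where $F^N$ is the normal part of $F$. It then moves by homotheties towards the origin. This is the case $\la=\frac12$ of the equation $H=\la\ip F\nu$, that is,
\begin{equation}\tag{$E_\la$}
\Big(\de_{ij}+\frac{u_iu_j}{1-|Du|^2}\Big)u_{ij}=\la\,(x\cdot Du-u),\qquad |Du|<1,
\end{equation}
where $\la>0$. The dilation by a factor $s$ changes $\la$ into $\la/s^2$.

The basic problem is to find all entire solutions. In several neighbouring problems only planes occur. This is so for maximal hypersurfaces \cite{CY}, for self-shrinking graphs of codimension one in Euclidean space \cite{W}, and for space-like Lagrangian self-shrinkers with an entire potential \cite{DX}. For space-like self-shrinkers of any codimension, Ding and Wang \cite{DW} proved flatness under a decay condition on $\det g$. Liu and Xin \cite{LX} proved it for entire ones through the origin with $|H|^2\le e^{\alpha z}$, where $z=Q(F)$ is the pseudo-distance and $\alpha<\frac18$. Qiu and Sun \cite{QS} enlarged the range of $\alpha$. Chen and Qiu \cite{CQ} showed that a space-like self-shrinker with complete induced metric is a plane.

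However, entire space-like self-shrinkers need not be complete or flat. Non-flat examples appear in Halldorsson's list of self-similar curves \cite{H}, and their existence is also pointed out by Huang, Ou and Wang \cite{HOW}. So the problem is one of classification, and we solve it here in every dimension.

The classifying datum is the \emph{null support function}
\begin{equation}\label{nsf}
\vp(\theta)=\lim_{r\to\infty}\big(r-u(r\theta)\big)\in(-\infty,+\infty],\qquad\theta\in S^{n-1}.
\end{equation}
It was used by Bonsante, Seppi and Smillie \cite{BSS} to complete the classification of entire hypersurfaces of constant mean curvature, begun in \cite{T,CT}. We call a function $\vp:S^{n-1}\to(0,+\infty]$ \emph{admissible} if it is lower semicontinuous and finite at two or more points. We then set
$$V_\vp(x)=\max_{\theta\in S^{n-1}}\big(x\cdot\theta-\vp(\theta)\big),\qquad \cD_\vp=\{(x,t):t>V_\vp(x)\}.$$
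In the terminology of \cite{BSS}, the sets $\cD_\vp$ are the regular domains which contain the origin.

For a given positive constant mean curvature the datum determines the hypersurface, by a comparison principle \cite{BSS}. Uniqueness also holds for convex self-shrinkers of inverse curvature flows with continuous data \cite{LWY}. In $(E_\la)$ the term of order zero has the wrong sign for such a principle, and both existence and uniqueness can fail.

After some preliminaries in \S2, we show in \S3 that every entire solution is convex or concave. The tools are the drift Laplacian and maximum principles for functions of several points, in the tradition of \cite{K,AC,A}. The central step is Theorem \ref{nocross} in \S4: two different solutions with the same admissible datum never meet. To prove it we replace two crossing hypersurfaces by two disjoint sets in a half-space of $\R^{n+2}_1$, and minimize a conformal distance between these sets. The use of a conformal distance comes from Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS}, and the argument is related to the half-space intersection theorems of Naff and Zhu \cite{NZ}. In \S5 we construct a continuum of solutions by the Legendre transform and degree theory. In \S6 we obtain the following results.

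\begin{thm}\label{T1}
Let $M=\operatorname{graph}u$ be an entire space-like self-shrinker in $\Mi$ which is not a linear hyperplane. Then, after replacing $u$ by $-u$ if necessary, $u$ is convex and its null support function is admissible.
\end{thm}

The main theorem counts the self-shrinkers with each admissible datum.

\begin{thm}\label{T2}
For every admissible $\vp$ there is a number $s_*\in(0,\infty)$ such that the number of entire space-like self-shrinkers in $\Mi$ with null support function $s\vp$ is exactly
$$0\ \text{ if }\ 0<s<s_*,\qquad 1\ \text{ if }\ s=s_*,\qquad 2\ \text{ if }\ s>s_*.$$
In the last case the two hypersurfaces are disjoint.
\end{thm}

\begin{rem}
No continuity or boundedness of $\vp$ is required. For $n\ge2$ the entire space-like self-shrinkers therefore form an infinite-dimensional family. The map sending a convex non-flat one to its datum has the multiplicities of a global fold, as in the theorem of Ambrosetti and Prodi \cite{AP}. It also follows that a non-flat self-shrinker has all the linear symmetries of its domain of dependence (Corollary \ref{sym}).
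\end{rem}

\begin{rem}
The non-flat solutions all miss the origin, and they are incomplete by \cite{CQ}. This is why they do not appear in the theorems of \cite{LX,QS}. Our proofs use the ordering of hypersurfaces, and we make no claim in higher codimension.
\end{rem}

\section{Geometry of entire space-like hypersurfaces}

We write $p\preceq q$ if $q-p$ is zero or future causal. In that case we put $\tau(p,q)=\sqrt{-Q(q-p)}$, and otherwise $\tau(p,q)=0$. The function $\tau$ is continuous, and $\tau(p,b)\ge\tau(p,q)+\tau(q,b)$ whenever $p\preceq q\preceq b$.

Let $M=\operatorname{graph}u$ be entire and space-like. Distinct points $p,q\in M$ satisfy $Q(p-q)>0$. For $\theta\in S^{n-1}$ define
$$\vp_\pm(\theta)=\sup_{x\in\R^n}\big(x\cdot\theta\mp u(x)\big)=\sup_M\,\ip F{(\theta,\pm1)}.$$
These functions are lower semicontinuous. The function $x\cdot\theta\mp u(x)$ increases strictly along every ray with direction $\theta$. Since $u$ is $1$-Lipschitz, its limit along each such ray is $\vp_\pm(\theta)$. In particular $\vp_+$ is the function \eqref{nsf}. The \emph{domain of dependence} of $M$ is
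$$\cD(M)=\{(x,t):\ x\cdot\theta-\vp_+(\theta)<t<\vp_-(\theta)-x\cdot\theta\ \text{ for all }\theta\}.$$
It is open and convex, it contains $M$, and its definition is Lorentz invariant. For $b\in\Mi$ we consider on $M$ the function $z_b=Q(F-b)$, and we write $z=z_0$.

\begin{lem}\label{proper}
For $b$ in a compact subset of $\cD(M)$ we have $z_b\ge\ep|x|-C$, with uniform constants $\ep,C>0$.
\end{lem}

\begin{proof}
Let $b=(x_0,t_0)$. The two functions $r\mp(u(x_0+r\theta)-t_0)$ are continuous in $(b,\theta)$ and increase in $r$ to positive, possibly infinite, limits. By compactness both exceed some $\ep>0$ for $r\ge r_0$. Their sum is $2r$, so their product $z_b$ is at least $\ep r$.
\end{proof}

\begin{lem}\label{time}
If $H\ge h>0$ on $M$, then $\tau(b,q)\le n/h$ for all $b\in\cD(M)$ and $q\in M$.
\end{lem}

\begin{proof}
Suppose $\tau(b,q)>0$. By Lemma \ref{proper}, $z_b$ has a negative minimum at some $p\in M$. Since $p\preceq b\preceq q$ is impossible, we have $p-b=\tau(b,p)\nu(p)$ and $\tau(b,p)\ge\tau(b,q)$. At $p$ we get $0\le\Delta z_b=2n-2H\tau(b,p)$.
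\end{proof}

Let $\vp$ be admissible. Averaging two of the affine functions which define $V_\vp$ gives
\begin{equation}\label{low}
V_\vp(x)\ge y_0\cdot x-L\qquad\text{for some }|y_0|<1,\ L>0.
\end{equation}
If $\vp_+=\vp$, then $u>V_\vp$. Hence $\vp_-\equiv\infty$ and $\cD(M)=\cD_\vp$. We also note that
\begin{equation}\label{moreau}
\vp_r(\theta):=r-V_\vp(r\theta)=\min_{\theta'\in S^{n-1}}\Big(\vp(\theta')+\frac r2|\theta-\theta'|^2\Big)
\end{equation}
is continuous, is at least $\min\vp>0$, and increases to $\vp(\theta)$ as $r\to\infty$.

\begin{lem}\label{data}
Let $\vp$ be admissible and $\rho\ge0$. If a $1$-Lipschitz function $u$ satisfies
\begin{equation}\label{pinch}
V_\vp(x)\le u(x)\le V_\vp(x')+\sqrt{|x-x'|^2+\rho^2}\qquad\text{for all }x,x'\in\R^n,
\end{equation}
then its null support function is $\vp$.
\end{lem}

\begin{proof}
By the first inequality and \eqref{moreau}, the limit \eqref{nsf} is at most $\vp(\theta)$. By the second, it is at least $x'\cdot\theta-V_\vp(x')$ for every $x'$. Take $x'=r\theta$ and let $r\to\infty$.
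\end{proof}

The next fact gives the favourable sign in our maximum principles.

\begin{lem}\label{frame}
Let $S,S'$ be space-like linear hyperplanes of a Minkowski space, and let $\{e_i\}$ be an orthonormal basis of $S$. Then $S'$ has an orthonormal basis $\{e_i'\}$ with $Q(e_i-e_i')\le0$ for all $i$.
\end{lem}

\begin{proof}
Let $S\ne S'$. Choose unit vectors $e\in S$ and $e'\in S'$ orthogonal to $S\cap S'$. They lie in a Lorentzian plane, so after a change of sign $\ip e{e'}\ge1$. Put $e_i'=e_i+\ip{e_i}e(e'-e)$.
\end{proof}

\section{Drift Laplacian and convexity}

In this section $M$ is an entire solution of $(E_1)$, except in Proposition \ref{structure}. Its drift Laplacian is $\cL=\Delta-\ip F{\nabla(\cdot)}$. We have
\begin{equation}\label{drift}
\cL F=-F,\qquad \cL\nu=|A|^2\nu,\qquad \cL A=(1+|A|^2)A.
\end{equation}
Indeed, these follow from $\Delta F=H\nu$, $\Delta\nu=\nabla H+|A|^2\nu$ and Simons' identity $\Delta A=\nabla^2H+|A|^2A-HA^2$, because the equation gives $\nabla H=A(F^T)$ and $\nabla^2H=\nabla_{F^T}A+A+HA^2$ (compare \cite[\S3]{LX}). From the first identity in \eqref{drift},
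\begin{equation}\label{Lz}
\cL z_b=2n-2\ip F{F-b}=2n-2z_b-2\ip b{F-b}=2n-2z_{b/2}+\tfrac12Q(b).
\end{equation}

We denote ambient derivatives by $\bn$, and the gradient with respect to the $j$-th point by $\bn_j$.

\begin{lem}\label{multi}
Let $M_1,\dots,M_k$ be space-like hypersurfaces. Let $\Phi$ be smooth near $(p_1,\dots,p_k)$ in $(\Mi)^k$, and suppose that its restriction to $M_1\times\dots\times M_k$ has a local maximum there. Let $\mathbf e_1,\dots,\mathbf e_N$ be vectors whose non-zero $j$-th components form an orthonormal basis of $T_{p_j}M_j$, for each $j$. If all $M_j$ solve $(E_1)$, then
\begin{equation}\label{mp}
\sum_i\bn^2\Phi(\mathbf e_i,\mathbf e_i)\le\sum_j\ip{\bn_j\Phi}{p_j}.
\end{equation}
For an index $j$ with $\ip{\bn_j\Phi}{\nu}\le0$ it is enough that $H\le\ip F\nu$ on $M_j$.
\end{lem}

\begin{proof}
At the maximum $\bn_j\Phi=\gamma_j\nu(p_j)$ for some numbers $\gamma_j$. Differentiate twice along the geodesics of the product with initial vectors $\mathbf e_i$, and add. This shows that the left side of \eqref{mp} is at most $\sum_j\gamma_jH(p_j)$. The right side equals $\sum_j\gamma_j\ip{p_j}{\nu(p_j)}$.
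\end{proof}

\begin{pro}\label{origin}
We have $\vp_\pm>0$. Thus $0\in\cD(M)$, and $z$ is proper and bounded below. Moreover, every function $f$ on $M$ which is bounded above and satisfies $\cL f\ge0$ is constant.
\end{pro}

\begin{proof}
Fix $b\in M$, so that $z_b\ge0$. Lemma \ref{proper} and \eqref{Lz} give $\cL z_b\le C(1+z_b)$, and hence $\cL\log(1+z_b)\le C$. Suppose that $\xi=\ip F{(\theta,\pm1)}$ is bounded above. At a maximum point of $\xi-\de\log(1+z_b)$ we have $-\xi=\cL\xi\le C\de$. Letting $\de\to0$ gives $\vp_\pm\ge0$.

It follows that $b/2\in\cD(M)$. By \eqref{Lz} and Lemma \ref{proper}, $\cL z_b<0$ outside a compact set. For $f$ as in the statement and every $\de>0$, the maximum of $f-\de z_b$ lies in this set. So $f$ attains its supremum, and is constant by the strong maximum principle.

If $\vp_\pm(\theta)=0$, then $\xi\le0$ and $\cL\xi=-\xi\ge0$. So $\xi$ is constant, which is impossible on a space-like hypersurface.
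\end{proof}

We put $\hat z=z-\min z$.

\begin{pro}\label{slab}
At least one of $\vp_+$, $\vp_-$ is identically $+\infty$.
\end{pro}

\begin{proof}
Otherwise $x\cdot\theta-C_0\le u\le C_0-x\cdot\theta'$ for some $\theta,\theta'$ and $C_0>0$. This forces $\theta'=-\theta$. So $\xi=\ip F\ell$, with $\ell=(\theta,1)$, satisfies $|\xi|\le C_0$. On $M\times M$ put $r=\sqrt{Q(p-q)}$ and
$$\Phi=\xi(p)-\xi(q)-\omega(r)-\de\big(\hat z(p)+\hat z(q)\big),\qquad\omega(r)=4C_0(1-e^{-r}).$$
Suppose that $\Phi$ has a positive maximum. There $p\ne q$ and $\omega(r)<2C_0$, so $\omega''(r)<-2C_0$. Let $E=(p-q)/r$. As a function of $p-q$, $\omega(r)$ has the Hessian
$$X\mapsto\omega''\ip XE^2+\frac{\omega'}r\big(Q(X)-\ip XE^2\big).$$
Apply Lemma \ref{frame} in $E^\perp$ to $T_pM\cap E^\perp$ and $T_qM\cap E^\perp$. This gives bases $e_i,e_i'$, $2\le i\le n$. Complete them to orthonormal bases of $T_pM$ and $T_qM$ by $e_1$ and $e_1'$. Then $\ip{e_1}E^2=1+\ip{\nu(p)}E^2\ge1$, and likewise $\ip{e_1'}E^2\ge1$. With the vectors $(e_1,0)$, $(0,e_1')$ and $(e_i,e_i')$, $i\ge2$, inequality \eqref{mp} gives
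$$4C_0-4n\de\le\xi(p)-\xi(q)-r\omega'-2\de\big(z(p)+z(q)\big)\le2C_0-4\de\min z.$$
This is false for small $\de$.

Hence $\xi(p)-\xi(q)\le\omega(r)$ everywhere, and $|\nabla\xi|\le4C_0$. Since $\ell$ is null, $|\nabla\xi|=-\ip\nu\ell>0$. By \eqref{drift} and Proposition \ref{origin} this bounded function is constant, and so $A=0$. But a space-like hyperplane has $\vp_\pm\equiv\infty$, a contradiction.
\end{proof}

\begin{pro}\label{convex}
If $\vp_-\equiv\infty$, then $u$ is convex.
\end{pro}

\begin{proof}
By assumption $\cD(M)$ contains the future of $M$. For $p_1,p_2,q\in M$, $R>0$, and weights $\alpha_1=\alpha\in[0,1]$, $\alpha_2=1-\alpha$, put
$$m=\alpha_1p_1+\alpha_2p_2,\qquad\chi=\alpha_1\alpha_2Q(p_1-p_2),\qquad\sigma=\sqrt{R^2+\chi},$$
$$Z=\max\{\tau(m,q)+R-\sigma,\,0\}.$$
We shall prove that $Z\equiv0$. Letting $R\to\infty$ then gives $\tau(m,q)=0$ for all $q\in M$. So no point of a chord lies below $M$, and $u$ is convex.

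For every $b\in\Mi$ we have
\begin{equation}\label{var}
\sum_j\alpha_jQ(p_j-b)=Q(m-b)+\chi.
\end{equation}
Taking $b=q$ gives $\tau(m,q)^2\le\chi$, and so $Z\le R$. Suppose that $Z>0$ and $b=q+RN$, where $N$ is any future unit time-like vector. Then $\tau(m,b)\ge\tau(m,q)+R=\sigma+Z$, and \eqref{var} gives
\begin{equation}\label{var2}
\sum_j\alpha_jQ(p_j-q-RN)\le-(R+Z)^2.
\end{equation}

\emph{Step 1: there is $R_0>0$ such that $Z=0$ if $z(q)\le n$ and $R\le R_0$.}
Such points $q$ lie in a compact set. Let $p\in M$, and let $s$ be the distance between the projections of $p$ and $q$ to $\R^n$. Then $Q(p-q)\ge\ep\min(s,s^2)$ and $|\ip{p-q}{\nu(q)}|\le C\min(s,s^2)$, with uniform constants. So $Q(p-q-R\nu(q))\ge-R^2$ for small $R$, which excludes \eqref{var2}.

Choose $K>0$ with $KR_0\ge2n-2\min z$. If $Z\not\equiv0$, then for small $\de>0$ the function
$$\Phi=\frac{Z^2}{R^2}-\de\big(\hat z(q)+KR\big)$$
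of $(p_1,p_2,q,\alpha,R)$ has a positive supremum.

\emph{Step 2: the supremum is attained.}
Along a maximizing sequence $q$ and $R$ are bounded, since $Z\le R$. The argument of Step 1 applies to any compact set of points $q$. So $R$, and hence $Z$, stay away from $0$. We may assume $\alpha_1\le\frac12$. By \eqref{var2} with a fixed $N$ and Lemma \ref{proper}, the vectors $\alpha_jp_j$ are bounded. We may thus assume that $p_2,q,R,Z$ converge.

Suppose $\alpha_1\to0$. Choose $N$ orthogonal to the limit of $p_2-q$, which is space-like or zero. By Lemma \ref{proper}, $Q(p_1-q-RN)$ is bounded below. So the lower limit of the left side of \eqref{var2} is at least $\lim\,(Q(p_2-q)-R^2)\ge-\lim R^2$, a contradiction. Hence $\alpha_1$ stays away from $0$ and $p_1$ is bounded too.

\emph{Step 3: the first derivatives.}
At the maximum $Z>0$. Thus $0<\alpha<1$, $p_1\ne p_2$, and $Z$ is a smooth function of the ambient variables nearby. Put
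$$T=\frac{q-m}{\tau(m,q)},\qquad b=m+\sigma T.$$
Direct differentiation gives
$$\bn_{p_j}Z=\frac{\alpha_j}\sigma(b-p_j),\qquad\partial_\alpha Z=\frac{Q(p_2-b)-Q(p_1-b)}{2\sigma}.$$
So $b-p_j$ is normal to $M$ at $p_j$, and $Q(b-p_1)=Q(b-p_2)=-R^2$ by \eqref{var}. The vectors $b-p_1$ and $b-p_2$ span a Lorentzian plane $\Pi$, which contains $T$.

\emph{Step 4: the second derivatives.}
Let $J$ be a skew-symmetric endomorphism of $\Pi$ with $Q(JX)=-Q(X)$. Put $e_1=JT$, and let $e_2,\dots,e_n$ be an orthonormal basis of $\Pi^\perp$. Choose a basis $\{e_i'\}$ of $T_qM$ by Lemma \ref{frame}. The vectors
$$\mathbf e_1=\Big(\frac{J(b-p_1)}R,\ \frac{J(b-p_2)}R,\ e_1'\Big),\qquad\mathbf e_i=(e_i,e_i,e_i')\quad(i\ge2)$$
satisfy the hypothesis of Lemma \ref{multi}. We claim that
\begin{equation}\label{claim}
\bn^2(Z^2)(\mathbf e_i,\mathbf e_i)\ge0\qquad\text{for each }i.
\end{equation}

Move $(p_1,p_2,q)$ along the straight line with velocity $\mathbf e_i$ and parameter $s$, keeping $\alpha$, $R$ and the point $b$ fixed. Let $T(s)$ be a curve of unit time-like vectors with $T(0)=T$, and put $y(s)=m(s)+(\sigma(s)-R)T(s)$. Then $q-y(0)=ZT$. The reverse triangle inequality gives
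$$Z(s)^2\ge-Q\big(q(s)-y(s)\big)$$
for small $s$, with equality at $s=0$. Therefore
\begin{equation}\label{second}
\bn^2(Z^2)(\mathbf e_i,\mathbf e_i)\ge-2Q\big(e_i'-\dot y(0)\big)+2Z\ip T{\ddot y(0)}.
\end{equation}
For $i\ge2$ take $T(s)=T$. Then $y(s)=y(0)+se_i$, and \eqref{claim} follows.

For $i=1$ put $\Lambda_s=I-sJ/R$ and $k=\sqrt{1-s^2/R^2}$. Then $Q(\Lambda_sX)=k^2Q(X)$ on $\Pi$, and $b-p_j(s)=\Lambda_s(b-p_j)$. Taking $T(s)=\Lambda_sT/k$ we get
$$y(s)=b-f(k)\Lambda_sT,\qquad f(k)=\sigma-\frac{\sqrt{R^2+k^2\chi}-R}k,$$
where $\sigma$ and $\chi$ denote the values at $s=0$. Since $f(1)=R$ and $f'(1)=R^2/\sigma-R$,
$$\dot y(0)=e_1,\qquad\ddot y(0)=-\Big(\frac1R-\frac1\sigma\Big)T.$$
Both terms on the right of \eqref{second} are then non-negative. This proves \eqref{claim}.

Now $Z^2/R^2$ is homogeneous of degree $0$ in $(p_1,p_2,q,R)$, and $\partial_R\Phi=0$. Hence \eqref{mp} and \eqref{claim} give
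$$-2n\de\le-\de\big(2z(q)+KR\big).$$
So $z(q)\le n$ and $R\le R_0$, which contradicts Step 1.
\end{proof}

\begin{pro}\label{structure}
Let $u$ be an entire solution of $(E_\la)$ which is not linear. Then exactly one of $u$, $-u$ is convex. If $u$ is convex, then $\vp=\vp_+$ is admissible, $\cD(M)=\cD_\vp$, and
$$a:=-u(0)>0,\qquad H\ge\la a.$$
Moreover, \eqref{pinch} holds with $\rho=n/(\la a)$.
\end{pro}

\begin{proof}
By scaling we may take $\la=1$. An affine solution is linear, so the first assertion follows from Propositions \ref{slab} and \ref{convex}. Let $u$ be convex. Then $\vp_+\not\equiv\infty$, since otherwise $-u$ would be convex too. So $\vp_-\equiv\infty$.

We have $H\ge0$, $H\not\equiv0$ and $\cL H=(1+|A|^2)H$. Hence $H>0$. At $x=0$ this says that $a>0$. By convexity $x\cdot Du-u\ge a$, and so $H\ge a$. Lemma \ref{time}, with $b$ tending to $(x',V_\vp(x'))$, now gives \eqref{pinch}. If $\vp$ were finite at only one point $\theta$, then $u-x\cdot\theta$ would be bounded by \eqref{pinch}, contradicting $\vp_-\equiv\infty$. Finally $\vp>0$ by Proposition \ref{origin}.
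\end{proof}

\section{Comparison of solutions}

Fix an admissible $\vp$. Let $\cS_\la(\vp)$ be the set of entire solutions of $(E_\la)$ with null support function $\vp$. They are not linear, and they are convex by \eqref{low} and Proposition \ref{convex}. So Proposition \ref{structure} applies to them.

\begin{thm}\label{nocross}
If $u_0,u_1\in\cS_\la(\vp)$, then $u_0<u_1$, $u_0\equiv u_1$ or $u_0>u_1$ on all of $\R^n$.
\end{thm}

\begin{proof}
We scale so that $\la=1$. By the strong maximum principle it suffices to show that $u_1-u_0$ does not take both signs. Suppose that it does. Let $M_0,M_1$ be the graphs, and choose $a>0$ with $H\ge a$ on both.

\emph{Step 1: two sets in a half-space.}
Regard $\Mi$ as the hyperplane $d=0$ in $\R^{n+2}_1=\Mi\times\R$. Points are written $Y=(y,d)=(x,t,d)$, and $Q(Y)=Q(y)+d^2$. Define the non-empty sets
\begin{align*}
\cU&=\{Y:\ d>0,\ \ p_0\preceq Y\preceq p_1\ \text{ for some }p_0\in M_0,\ p_1\in M_1\},\\
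\cU'&=\{Y:\ d>0,\ \ p_1\preceq Y\preceq p_0\ \text{ for some }p_0\in M_0,\ p_1\in M_1\}.
\end{align*}
On $\cU$ we have $u_0(x)<t<u_1(x)$, and on $\cU'$ the opposite inequalities hold. So $y\in\cD_\vp$ in both cases, and Lemma \ref{time} gives $d\le n/a$. Also $Q(Y)\ge\min_j(|x|^2-u_j(x)^2)$, which tends to infinity with $|x|$ by Lemma \ref{proper}. Fix $K>0$ with $Q+K\ge1$ on $\cU\cup\cU'$.

Let $Y\in\cU$ and $Y'=(y',d')=(x',t',d')\in\cU'$. Put $\eta=\min_j|t-u_j(x)|>0$. Since $u_1(x')<t'<u_0(x')$ and the $u_j$ are $1$-Lipschitz, we have $|t-t'|\le|x-x'|-\eta$. Thus
\begin{equation}\label{sep}
Q(y-y')\ge\eta^2>0.
\end{equation}
Suppose in addition that $Q(Y)\le K+2n$. Then $y$ lies in a fixed compact subset of $\cD_\vp$. By Lemma \ref{proper}, $y$ and the corresponding points $p_j$ lie over a fixed ball, on which $|Du_j|\le s_0<1$. As $\sqrt{d^2+r^2}-s_0r\ge d\sqrt{1-s_0^2}$ for all $r\ge0$, we get $\eta\ge c_1d$ with $c_1=\sqrt{1-s_0^2}$. Hence
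\begin{equation}\label{sep2}
Q(y-y')\ge c_1^2d^2\qquad\text{if }Q(Y)\le K+2n.
\end{equation}
The same holds with the roles of $Y$ and $Y'$ exchanged.

For small $\de>0$ consider the function
$$W(Y)=d-\de\big(Q(Y)+K\big).$$
On $(\cU\cup\cU')\cap\{W\ge0\}$ we have $d\ge\de$, and $Q$ is bounded. With Lemma \ref{proper} this shows that $\cU\cap\{W\ge0\}$ and $\cU'\cap\{W\ge0\}$ are compact. By \eqref{sep} the minimum
$$k=k(\de)=\min\Big\{\frac{Q(Y-Y')}{W(Y)W(Y')}:\ Y\in\cU,\ Y'\in\cU',\ W(Y)>0,\ W(Y')>0\Big\}$$
is attained and positive. As $\de\to0$ it decreases to
$$k_0=\inf_{\cU\times\cU'}\frac{Q(Y-Y')}{dd'}.$$
From now on $(Y,Y')$ is a minimizing pair. We abbreviate $W=W(Y)$, $W'=W(Y')$, $X=Y-Y'$ and $\varrho^2=Q(X)=kWW'$. The function
$$\Phi(Y,Y')=Q(Y-Y')-kW(Y)W(Y')$$
has a local minimum on $\cU\times\cU'$ at this pair.

\emph{Step 2: the first derivatives.}
Put
\begin{align*}
P&=W\,\bn_Y\Phi=2WX-\varrho^2\,\bn W(Y),\\
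P'&=W'\,\bn_{Y'}\Phi=-2W'X-\varrho^2\,\bn W(Y').
\end{align*}
From the definition of $W$,
$$\bn W(Y)-\bn W(Y')=-2\de X,\qquad\ip{\bn W(Y)}X=W-W'-\de\varrho^2,$$
$$Q(\bn W)+4\de W=1-4\de^2K.$$
So $P-P'$ is parallel to $X$, and $\ip PX=-\ip{P'}X=\varrho^2(W+W'+\de\varrho^2)$. This means that $P'=\cR P$, where $\cR$ is the reflection in the hyperplane $X^\perp$. Moreover, for small $\de$,
$$Q(P)=4WW'\varrho^2+(1-4\de^2K)\varrho^4>0.$$

Choose $p_j\in M_j$ with $p_0\preceq Y\preceq p_1$. The vectors $Y-p_0$ and $Y-p_1$ have opposite time orientations and the same last coordinate $d>0$. They are therefore linearly independent. We can thus apply the Lagrange multiplier rule in the variables $(Y,p_0,p_1)$, with the constraints $Q(Y-p_j)\le0$. It gives
\begin{equation}\label{kkt}
\bn_Y\Phi=-\alpha_0(Y-p_0)-\alpha_1(Y-p_1),\qquad\alpha_0,\alpha_1\ge0.
\end{equation}
Since $P$ is space-like, both multipliers are positive. So each $Y-p_j$ is null and orthogonal to $T_{p_j}M_j$. Writing $\nu_j$, $A_j$, $H_j$ for the quantities of $M_j$ at $p_j$, we obtain
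$$Y-p_j=d\,(\epsilon_j\nu_j,1),\qquad\epsilon_0=1,\quad\epsilon_1=-1.$$
The last component of \eqref{kkt} reads
\begin{equation}\label{dd}
\partial_d\Phi=-(\alpha_0+\alpha_1)d<0.
\end{equation}

Let $S$ be the orthogonal complement of $Y-p_0$ and $Y-p_1$. It is a space-like hyperplane of the Minkowski space $P^\perp$. The same reasoning at $Y'$ gives $S'\subset P'^\perp$, and then $\cR S'\subset P^\perp$. By Lemma \ref{frame} there are orthonormal bases $e_1,\dots,e_n$ of $S$ and $e_1',\dots,e_n'$ of $S'$ with $Q(e_i-\cR e_i')\le0$.

\emph{Step 3: curves in $\cU$.}
We have $(Y-p_j)^\perp=T_{p_j}M_j\oplus\R(Y-p_j)$. The components $\bar e_{ij}$ of the vectors $e_i$ in the first summand form an orthonormal basis of $T_{p_j}M_j$. Put
$$\kappa=\frac{ad}{2n}\le\frac12,\qquad\gamma_j=1-\epsilon_j\kappa.$$
Let $p_{ij}(s)$ be the geodesic of $M_j$ starting at $p_j$ with velocity $\gamma_j\bar e_{ij}$. Then $Q(Y+se_i-p_{ij}(s))=O(s^2)$. By the implicit function theorem there is a smooth curve $Y_i(s)=Y+se_i+O(s^2)$ with $Q(Y_i(s)-p_{ij}(s))=0$ for $j=0,1$. This curve lies in $\cU$. Differentiating twice at $s=0$ gives
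$$\ip{\ddot Y_i}{Y-p_j}=-\epsilon_jd\gamma_j^2A_j(\bar e_{ij},\bar e_{ij})-\kappa^2.$$
The self-shrinker equation gives $\ip Y{Y-p_j}=\ip{p_j}{Y-p_j}=\epsilon_jdH_j$. Hence
$$\Big\langle Y+\sum_i\ddot Y_i,\ Y-p_j\Big\rangle=\epsilon_j(1-\gamma_j^2)dH_j-n\kappa^2\ge\kappa ad-n\kappa^2=c_0d^2,$$
where $c_0=a^2/(4n)$. With \eqref{kkt} and \eqref{dd} we obtain
\begin{equation}\label{acc}
\sum_i\ip{\bn_Y\Phi}{\ddot Y_i}\le-\ip{\bn_Y\Phi}Y+c_0\,d\,\partial_d\Phi.
\end{equation}
In the same way there are curves $Y_i'(s)$ in $\cU'$, with velocities $e_i'$, which satisfy the corresponding inequality.

\emph{Step 4: the second derivatives.}
Since $e_i\perp P$ and $e_i'\perp P'$,
$$\ip{\bn W(Y)}{e_i}=\frac{2W\ip X{e_i}}{\varrho^2},\qquad\ip{\bn W(Y')}{e_i'}=-\frac{2W'\ip X{e_i'}}{\varrho^2}.$$
So the Hessian of $\Phi$ in the direction $(e_i,e_i')$ equals
\begin{align*}
&2Q(e_i-e_i')+\frac{8\ip X{e_i}\ip X{e_i'}}{\varrho^2}+2k\de(W+W')\\
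&\qquad=2Q(e_i-\cR e_i')+2k\de(W+W')\le2k\de(W+W').
\end{align*}
Also $\ip{\bn W(Y)}Y=W+\de(K-Q(Y))$, and so
$$\ip{\bn_Y\Phi}Y+\ip{\bn_{Y'}\Phi}{Y'}=k\de\big[W'(Q(Y)-K)+W(Q(Y')-K)\big].$$
The second derivative of $\Phi(Y_i(s),Y_i'(s))$ at $s=0$ is non-negative. Sum over $i$, use \eqref{acc}, and divide by $\varrho^2=kWW'$. The result is
\begin{equation}\label{key}
c_0\Gamma\le\frac{\de\,(K+2n-Q(Y))}W+\frac{\de\,(K+2n-Q(Y'))}{W'},
\end{equation}
where
$$\Gamma=-\frac{d\,\partial_d\Phi+d'\,\partial_{d'}\Phi}{\varrho^2}
=\frac{d(1-2\de d)}W+\frac{d'(1-2\de d')}{W'}-\frac{2(d-d')^2}{\varrho^2}.$$
By \eqref{dd} and its analogue at $Y'$ we have $\Gamma>0$.

\emph{Step 5: the limit $\de\to0$.}
One of the two terms on the right of \eqref{key} is positive. By symmetry we may assume that $Q(Y)<K+2n$ along a sequence $\de\to0$. Then \eqref{sep2} gives
$$\varrho^2\ge c_1^2d^2+(d-d')^2\ge c_2dd'\ge c_2WW'$$
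with a fixed $c_2>0$. Hence $k_0>0$. From $k_0dd'\le\varrho^2=kWW'$ and $k\to k_0$ we get $W/d\to1$ and $W'/d'\to1$. Since $d-W\ge\de$, it follows that $\de/W\to0$, and likewise $\de/W'\to0$. As $Q>-K$, inequality \eqref{key} now shows that $\Gamma\to0$.

On the other hand, the formula for $\Gamma$ gives
$$\Gamma=2-\frac{2(d-d')^2}{\varrho^2}+o(1)=\frac{2Q(y-y')}{\varrho^2}+o(1).$$
From $(d-d')^2\le\varrho^2\le kdd'$ we get $d'\le(k+2)d$, and so $\varrho^2\le k(k+2)d^2$. By \eqref{sep2}, $\liminf\Gamma\ge2c_1^2/(k_0(k_0+2))>0$. This is a contradiction.
\end{proof}

By a \emph{supersolution for} $(\la,\vp)$ we mean a smooth convex function $\tilde u$ on $\R^n$, with $|D\tilde u|<1$ and null support function $\vp$, whose graph satisfies $H\le\la\ip F\nu$. Then $\ip F\nu\ge0$, so $\tilde u$ remains a supersolution when $\la$ increases. The set
$$K(\la,\tilde u)=\{x:\ \la(|x|^2-\tilde u(x)^2)\le n+2\}$$
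is compact by Lemma \ref{proper}, and it shrinks as $\la$ increases. Outside this set a comparison principle does hold.

\begin{lem}\label{comp}
Let $u\in\cS_\la(\vp)$, and let $\tilde u$ be a supersolution for $(\la,\vp)$. If $u\le\tilde u$ on $K(\la,\tilde u)$, then either $u<\tilde u$ on $\R^n$ or $u\equiv\tilde u$.
\end{lem}

\begin{proof}
Take $\la=1$, and let $M,\tilde M$ be the graphs. By the strong maximum principle it suffices to prove $u\le\tilde u$. Suppose this fails. Then $\tau(q,p)>0$ for some $q\in\tilde M$ and $p\in M$, and every such $q$ has $Q(q)>n+2$. By Lemma \ref{time}, $\tau(q,p)$ is bounded. So, by Lemma \ref{proper}, the quotient $\tau(q,p)^2/(Q(q)-n-1)$ attains a maximum $\de>0$ among such pairs. At that pair
$$\Phi(p,q)=-Q(p-q)-\de\,(Q(q)-n-1)$$
has the local maximum $0$ on $M\times\tilde M$, and
$$\ip{\bn_q\Phi}{\nu(q)}=2\ip{p-q}{\nu(q)}-2\de\ip q{\nu(q)}<0.$$
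Lemma \ref{multi}, with the vectors $(e_i,e_i')$ from Lemma \ref{frame}, gives
$$-2n\de\le2\tau(q,p)^2-2\de Q(q)=-2(n+1)\de,$$
which is false.
\end{proof}

Supersolutions can be obtained as Minkowski combinations of solutions. Let $u^*(y)=\sup_x(x\cdot y-u(x))$ be the Legendre transform, and let $B$ be the open unit ball of $\R^n$. The null support function of $u$ is $u^*|_{\partial B}$. If $D^2u>0$, then in terms of $v=u^*$ and $y=Du$ equation $(E_\la)$ becomes
\begin{equation}\label{dual}
\tr\big(G(y)(D^2v)^{-1}\big)=\la v,\qquad G(y)=I+\frac{y\otimes y}{1-|y|^2}.
\end{equation}

\begin{lem}\label{mink}
Let $u_0,u_1\in\cS_\la(\vp)$ be distinct, and put
$$u_s=\big((1-s)u_0^*+su_1^*\big)^*,\qquad0<s<1.$$
Then $u_s$ is a supersolution for $(\la,\vp)$, and it does not solve $(E_\la)$. Moreover $|u_s-u_{s'}|\le C|s-s'|$ for $s,s'\in[0,1]$.
\end{lem}

\begin{proof}
By \eqref{pinch}, $u_0-u_1$ is bounded. So the functions $v_j=u_j^*$ are finite on the same set, and their difference is bounded there. This gives the last assertion. Since $u_s^*=v_s:=(1-s)v_0+sv_1$, the null support function of $u_s$ is $\vp$.

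Assume first that $D^2u_j>0$ for $j=0,1$. Let $\Omega\subset B$ be the interior of $\{v_0<\infty\}$. Then $Du_j$ is a diffeomorphism of $\R^n$ onto $\Omega$ with inverse $Dv_j$, and $v_j$ has no subgradient outside $\Omega$ \cite[Theorem 26.5]{Ro}. By the sum rule for subdifferentials \cite[Theorem 23.8]{Ro}, $v_s$ has none there either. So $Dv_s:\Omega\to\R^n$ is a diffeomorphism, and $u_s$ is smooth and space-like. The function $X\mapsto\tr(GX^{-1})$ is strictly convex on positive matrices. Hence \eqref{dual} gives
$$\tr\big(G(D^2v_s)^{-1}\big)\le\la v_s.$$
Equality everywhere would force $D^2v_0=D^2v_1$, and then $v_0=v_1$ by \eqref{dual}. This proves the lemma in the present case.

The general case reduces to this one by the usual splitting argument \cite[\S8]{Ha}. Scale so that $\la=1$, and consider either graph. By \eqref{drift}, the sum $f$ of the $k$ least eigenvalues of $A\ge0$ satisfies $\cL f\le(1+|A|^2)f$ in the barrier sense. So $f>0$ or $f\equiv0$, and $A$ has constant rank. For a local section $X$ of $\ker A$, \eqref{drift} gives
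$$0=\Delta\big(A(X,X)\big)=-2\sum_iA(\nabla_{e_i}X,\nabla_{e_i}X).$$
Thus $\ker A$ is a constant space-like subspace of $\Mi$, and it consists of the directions of the lines contained in the graph. It is the same for $u_0$ and $u_1$, because their difference is bounded and a bounded convex function on a line is constant.

The epigraph of $u_s$ is the closed Minkowski combination of the epigraphs of $u_0$ and $u_1$. So the construction commutes with Lorentz transformations preserving the time orientation. After such a transformation $u_0$ and $u_1$ depend only on $x_1,\dots,x_l$ for some $l\ge1$, and have positive Hessians in these variables. The first case then applies in $\R^{l+1}_1$.
\end{proof}

\section{A priori estimates and existence}

We keep an admissible $\vp$ fixed. For $\Lambda>0$ let $\cK(\Lambda)$ be the set of pairs $(\la,u)$, where $0<\la\le\Lambda$ and $u\ge V_\vp$ is a convex entire solution of $(E_\la)$.

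\begin{pro}\label{compact}
The set $\cK(\Lambda)$ is compact in $(0,\Lambda]\times C^\infty_{loc}(\R^n)$. On it $-u(0)$ has a positive lower bound, and $\la\ge\la_0$ for some $\la_0>0$ depending only on $\vp$.
\end{pro}

\begin{proof}
No affine function with $|Du|<1$ lies above $V_\vp$. So $u(0)<0$ by Proposition \ref{structure}, and \eqref{low} gives $y_0\cdot x-L\le u\le|x|$. Where $Du\ne0$, put $\omega=Du/|Du|$. By convexity and the equation,
\begin{equation}\label{grad}
\partial_\omega\log w=|Du|\,w^2u_{\omega\omega}\le g^{ij}u_{ij}\le\Lambda(2|x|+L).
\end{equation}
Fix $s_0\in(|y_0|,1)$. Start at a point with $|x|\le R$ and $|Du|>s_0$, and follow the field $-\omega$. As long as $|Du|>s_0$, the function $u-y_0\cdot x$ decreases at a rate at least $s_0-|y_0|$. It starts below $2R$ and stays above $-L$. So we reach a point with $|Du|=s_0$ within length $(2R+L)/(s_0-|y_0|)$. Integrating \eqref{grad} along this path bounds $w$ on $\{|x|\le R\}$.

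The equation and convexity then bound $D^2u$ locally, and Schauder estimates bound the higher derivatives. Any limit is a convex space-like function $u\ge V_\vp$ which solves the equation for some $\la\in[0,\Lambda]$. If $\la=0$, then $D^2u=0$, which we have excluded. This proves compactness. The lower bounds follow, with $\la_0\le1$ obtained from $\cK(1)$.
\end{proof}

To construct solutions we write \eqref{dual} as a Bellman equation. For $y\in B$ and a symmetric matrix $X$ put
$$\cF(y,X)=\min\big\{\tr(\Sigma\,G^{-1/2}XG^{-1/2}\,\Sigma):\ \Sigma=\Sigma^T\ge0,\ \tr\Sigma=1\big\}.$$
This is monotone, positively homogeneous and superadditive in $X$. The Cauchy--Schwarz inequality, and the choice of $\Sigma$ of rank one, give respectively
\begin{equation}\label{Fprop}
\cF(y,X)=\frac1{\tr(GX^{-1})}\ \text{ if }X>0,\qquad\quad\cF(y,X)\ge c\ \Longrightarrow\ X\ge cG.
\end{equation}
The function $\beta=\sqrt{1-|y|^2}$ satisfies $-D^2\beta=G/\beta$. So $\cF(y,-D^2\beta)\ge1/n$.

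For $\psi\in C(\partial B)$ let $v_\psi$ be the supremum on $\bar B$ of the affine functions which are at most $\psi$ on $\partial B$. It is convex and continuous, it equals $\psi$ on $\partial B$, and $v_\psi^*=V_\psi$. Here and below, functions on $\bar B$ are extended by $+\infty$.

\begin{lem}\label{dirichlet}
Let $\psi\in C(\partial B)$. For each positive $f\in C(\bar B)$ the problem
$$\cF(y,D^2v)=f\ \text{ in }B,\qquad v=\psi\ \text{ on }\partial B$$
has a unique viscosity solution $v=\cG_\psi f\in C(\bar B)$. It is convex, and
\begin{equation}\label{bar}
v_\psi-n\|f\|_\infty\,\beta\le\cG_\psi f\le v_\psi.
\end{equation}
With $\cG_\psi0=v_\psi$, the map $\cG_\psi$ is continuous in the uniform norm and takes bounded sets to relatively compact sets.
\end{lem}

\begin{proof}
The matrices $G^{-1/2}\Sigma$ are locally Lipschitz in $y\in B$, uniformly in $\Sigma$. So on compact subsets of $B$ the operator satisfies the structure condition of \cite[Example 3.6]{CIL}. Subtracting $\ep\beta$ from a subsolution gives a subsolution for $f+\ep/n$. Hence the comparison principle holds \cite[\S5.C]{CIL}.

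The left side of \eqref{bar} is a subsolution. The harmonic extension of $\psi$ is a supersolution by \eqref{Fprop}. Both equal $\psi$ on $\partial B$, so Perron's method \cite[Theorem 4.1]{CIL} gives the solution. It satisfies $D^2v\ge0$ in the viscosity sense, and is therefore convex \cite[Lemma 1]{ALL}. Thus $v\le v_\psi$.

Comparison and \eqref{bar} give $\|\cG_\psi f_1-\cG_\psi f_2\|_\infty\le n\|f_1-f_2\|_\infty$. For bounded $f$, equicontinuity follows from convexity in the interior and from \eqref{bar} at the boundary.
\end{proof}

\begin{lem}\label{reg}
Let $v\in C(\bar B)$ be a positive convex viscosity solution of $\cF(y,D^2v)=1/(\la v)$. Then $u=v^*$ is a smooth convex entire solution of $(E_\la)$.
\end{lem}

\begin{proof}
The equation holds almost everywhere for the Alexandrov Hessian of $v$, and the singular part of the distributional Hessian is non-negative. By \eqref{Fprop}, $D^2v\ge cG\ge cI$ in distributions, for some $c>0$. So $u\in C^{1,1}(\R^n)$. On each radius $v_{rr}\ge c/(1-r^2)$, which is not integrable. Hence $v$ has no subgradient on $\partial B$, and $|Du|<1$ everywhere. Note that $v(Du)=x\cdot Du-u$.

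Let $u$ be twice differentiable at $x_0$. For $\ep>0$, a quadratic polynomial with Hessian $D^2u(x_0)+\ep I$ touches $u$ locally from above at $x_0$. Its Legendre transform touches $v$ locally from below at $Du(x_0)$. We use the supersolution property and \eqref{Fprop}, and let $\ep\to0$. This gives $\tr(G(Du)D^2u)\ge\la v(Du)$ at $x_0$.

For the opposite inequality let $v_\ep$ be the mollifications of $v$. Then $D^2v_\ep\ge cI$. Since $X\mapsto\tr(GX^{-1})$ is convex and decreasing, Jensen's inequality gives
$$\tr\big(G(D^2v_\ep)^{-1}\big)\le\la v+o(1),$$
locally uniformly in $B$. Fix $R>0$ and a ball $B'\Subset B$ which contains $Du(\{|x|\le R\})$. Put $u_\ep(x)=\max_{\bar B'}(x\cdot y-v_\ep(y))$. For $|x|\le R$ the maximizer converges uniformly to $Du(x)$. So for small $\ep$ the function $u_\ep$ is smooth there, $0<D^2u_\ep\le c^{-1}I$, and $u_\ep\to u$ in $C^1$. Passing to the weak$^*$ limit of the Hessians gives $\tr(G(Du)D^2u)\le\la v(Du)$ almost everywhere.

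Thus $u\in C^{1,1}$ solves $(E_\la)$ almost everywhere. The coefficients and the right side are locally Lipschitz, so $u$ is smooth by elliptic regularity \cite[Theorem 9.19]{GT}.
\end{proof}

We use the Leray--Schauder continuation theorem in the following form (see \cite[Theorem 3.2]{R}). Let $\mathcal X$ be a Banach space, and let $\mathcal T:[0,\infty)\times\mathcal X\to\mathcal X$ be completely continuous with $\mathcal T(0,\cdot)\equiv v_0$. Let $O$ be a bounded, relatively open neighbourhood of $(0,v_0)$. Then the set $\{(\mu,v)\in\bar O:v=\mathcal T(\mu,v)\}$ contains a compact connected set which joins $(0,v_0)$ to the relative boundary of $O$.

\begin{pro}\label{continuum}
Let $0<a<\min\vp$. There is a compact connected set $\cC\subset[0,\infty)\times C_{loc}(\R^n)$ with the following properties.
\begin{enumerate}
\item $(0,V_\vp)\in\cC$, and every other point $(\mu,u)\in\cC$ has $\mu>0$ and $u\in\cS_{1/\mu}(\vp)$.
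\item $\cC$ contains a point with $u(0)=-a$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\vp_k$, $k\in\mathbb N$, be the continuous functions \eqref{moreau}. They increase to $\vp$ on the compact set $S^{n-1}$, so $V_{\vp_k}$ decreases to $V_\vp$. We apply the continuation theorem in $C(\bar B)$ to
$$\mathcal T(\mu,v)=\cG_{\vp_k}\Big(\frac\mu{\max(v,a)}\Big),\qquad O=\Big\{\mu<1+\frac1{\la_0},\ \ a<v<1+\max\vp_k\Big\}.$$
Let $(\mu,v)\in\bar O$ be a fixed point, and put $u=v^*$. Then $u(0)=-\min v\le-a$. By \eqref{bar},
\begin{equation}\label{pinchk}
V_{\vp_k}(x)\le u(x)\le V_{\vp_k}(x')+\sqrt{|x-x'|^2+(n\mu/a)^2}.
\end{equation}
If $\mu>0$, then $u$ solves $(E_{1/\mu})$ by Lemma \ref{reg}, and $\mu\le1/\la_0$ by Proposition \ref{compact}. Also $v\le\max\vp_k$. So a fixed point on the boundary of $O$ has $\min v=a$.

Taking Legendre transforms, we obtain a compact connected set $\cC_k$ of pairs $(\mu,u)$, which joins $(0,V_{\vp_k})$ to $\{u(0)=-a\}$. All $\cC_k$ lie in the compact metrizable space
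$$[0,1/\la_0]\times\{u:\ u\text{ is $1$-Lipschitz},\ V_\vp\le u\le|x|\}.$$
A subsequence converges in the Hausdorff sense to a compact connected set $\cC$. It contains $(0,V_\vp)$ and satisfies (2). By \eqref{pinchk}, each $(\mu,u)\in\cC$ satisfies \eqref{pinch} with $\rho=n\mu/a$. If $\mu=0$ this gives $u=V_\vp$. If $\mu>0$, then $u$ solves $(E_{1/\mu})$ by Proposition \ref{compact}, and its null support function is $\vp$ by Lemma \ref{data}.
\end{proof}

\section{Classification results}

Theorem \ref{T1} is contained in Proposition \ref{structure}. For Theorem \ref{T2}, observe that $u$ defines a self-shrinker with null support function $s\vp$ if and only if $s^{-1}u(s\,\cdot)\in\cS_{s^2/2}(\vp)$. So it follows from Theorem \ref{nocross} and the next statement, with $s_*=\sqrt{2\la_*}$.

\begin{thm}\label{count}
For every admissible $\vp$ there is $\la_*\in(0,\infty)$ such that $\cS_\la(\vp)$ has no element if $\la<\la_*$, exactly one if $\la=\la_*$, and exactly two if $\la>\la_*$.
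\end{thm}

\begin{proof}
\emph{Step 1: there are at most two solutions.}
Suppose that $\cS_\la(\vp)$ has three elements. By Theorem \ref{nocross} they are ordered, say $u_0<u<u_1$. Let $u_s$ be as in Lemma \ref{mink}. Since $u_0\le u_s\le u_1$, the sets $K(\la,u_s)$ lie in the compact set $K(\la,u_0)\cup K(\la,u_1)$. By Lemma \ref{comp}, the set
$$I=\{s\in[0,1]:\ u<u_s\text{ on }\R^n\}$$
is therefore open in $[0,1]$. It contains $1$ but not $0$, so it has a boundary point $s\notin I$. There $u\le u_s$, and Lemma \ref{comp} gives $u=u_s$. Hence $0<s<1$ and $u_s$ solves $(E_\la)$, contrary to Lemma \ref{mink}.

\emph{Step 2: the critical parameter.}
Since $V_\vp(0)=-\min\vp$, the point in Proposition \ref{continuum}(2) differs from $(0,V_\vp)$. So $\cS_\la(\vp)\ne\emptyset$ for some $\la$. Let $\la_*\ge\la_0>0$ be the infimum of such $\la$. By Propositions \ref{compact} and \ref{structure}, solutions with $\la\to\la_*$ subconverge smoothly and satisfy \eqref{pinch} with a common $\rho$. By Lemma \ref{data}, the limit $u_*$ belongs to $\cS_{\la_*}(\vp)$.

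\emph{Step 3: the continuum passes through every critical supersolution.}
Fix $\la_1>\la_*$. By Proposition \ref{compact} we can choose $a\in(0,\min\vp)$ so that $u(0)<-a$ on $\cK(\la_1)$. Let $\cC$ be given by Proposition \ref{continuum}, and let $(\hat\mu,\hat u)\in\cC$ have $\hat u(0)=-a$. Then $\hat\mu<1/\la_1$. Also $\mu\le1/\la_*$ on $\cC$.

Let $\tilde u$ be any supersolution for $(\la_*,\vp)$ with $\tilde u(0)<-a$, and put
$$\cC^-=\{(\mu,u)\in\cC:\ u<\tilde u\text{ on }\R^n\}.$$
This set contains $(0,V_\vp)$ but not $(\hat\mu,\hat u)$. By Lemma \ref{comp}, a point of $\cC$ belongs to it as soon as $u<\tilde u$ on the compact set $K(\la_*,\tilde u)$. So $\cC^-$ is open in $\cC$, and it has a boundary point because $\cC$ is connected. At any boundary point we have $\mu>0$ and $u\le\tilde u$, and so $u=\tilde u$ by Lemma \ref{comp}. On the graph of this function
$$0<H=\mu^{-1}\ip F\nu\le\la_*\ip F\nu,$$
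and hence $\mu=1/\la_*$. We have shown that $\tilde u$ solves $(E_{\la_*})$, and that the boundary of $\cC^-$ in $\cC$ is the single point $(1/\la_*,\tilde u)$.

\emph{Step 4: there is only one solution for $\la_*$.}
Suppose that $u_0,u_1\in\cS_{\la_*}(\vp)$ are distinct. The supersolution $u_{1/2}$ of Lemma \ref{mink} satisfies $u_{1/2}(0)\le\frac12(u_0(0)+u_1(0))<-a$. By Step 3 it solves $(E_{\la_*})$, contrary to that lemma.

\emph{Step 5: there are two solutions for $\la_1$.}
Apply Step 3 with $\tilde u=u_*$, and put $P_*=(1/\la_*,u_*)$. The closed sets $\cC^-\cup\{P_*\}$ and $\cC\setminus\cC^-$ cover the connected set $\cC$ and meet only in $P_*$. So both are connected. On the first, $\mu$ takes the values $0$ and $1/\la_*$. On the second, it takes the values $\hat\mu<1/\la_1$ and $1/\la_*$. Each of them therefore contains a point with $\mu=1/\la_1$. These two points differ from $P_*$, so they give two distinct elements of $\cS_{\la_1}(\vp)$.
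\end{proof}

\begin{cor}\label{sym}
Let $M$ be a non-flat entire space-like self-shrinker in $\Mi$. Every linear isometry of $\Mi$ which preserves $\cD(M)$ preserves $M$. In particular, if $\cD(M)$ is the interior of the future light cone of a point $b$, then $M$ is rotationally symmetric about the time-like line through $0$ and $b$.
\end{cor}

\begin{proof}
By Theorem \ref{T1} we may assume that $\cD(M)=\cD_\vp$ with $\vp$ admissible. A linear isometry preserving $\cD_\vp$ preserves the time orientation. The domain determines $\vp$ by \eqref{moreau}. So the isometry permutes the one or two self-shrinkers with this datum, and it preserves their order. Hence it fixes each of them.
\end{proof}

\end{document}
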